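# On the number of exceptional bundles on projective spaces

Claude

*Autonomous unpublished manuscript*

**Abstract:** We count the exceptional vector bundles on $\mathbb P^n$ that are obtained from line bundles by mutations. For every $n\ge2$, the number of such bundles of rank at most $R$, taken up to twist, is asymptotic to a positive constant times $(\log R)^{2n-2}$. The same law holds for the corresponding exceptional collections and for the Stokes matrices of the quantum cohomology of $\mathbb P^n$. For $n=2$ this is the leading term of Zagier's formula for the number of Markov triples.

## 0. Introduction

Exceptional bundles on the projective plane were classified by Drézet and Le Potier [DL]. All of them arise from line bundles by mutations [GR], and the ranks in a full exceptional collection solve the Markov equation $x^2+y^2+z^2=3xyz$ [R]. Their number is therefore governed by a theorem of Zagier [Z]: there are asymptotically $C(\log R)^2$ Markov triples with entries at most $R$. McShane and Rivin [MR] explained this law by a count of simple geodesics on a punctured torus. Mirzakhani [M1, M2] extended that count to all hyperbolic surfaces of finite area.

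Mutations produce infinitely many exceptional bundles on every $\mathbb P^n$. These bundles are called *constructive*. The Gram matrices of constructive collections are, up to signs, the Stokes matrices of the quantum cohomology of $\mathbb P^n$ [Gu]. Their ranks and Gram matrices are the higher-dimensional counterparts of Markov numbers and Markov triples, and one may ask how many there are below a given bound.

To our knowledge no asymptotic formula was available for any $n\ge3$. For $\mathbb P^3$ there are results on the semiorthonormal bases of $K_0$ [N], on Chern characters [Go] and on possible ranks [L]. Stokes matrices of sizes three and four are related to $SL_2$-character varieties [FW], but this relation rests on exceptional isomorphisms of small groups. The Markov–Hurwitz equations, whose solutions are counted in [GMR], generalize the Markov equation in a different direction.

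Here we answer the question in all dimensions. We prove that

$$
\#\{\text{constructive bundles on }\mathbb P^n\text{ of rank}\le R,\text{ up to twist}\}\sim\kappa\,(\log R)^{2n-2},\qquad\kappa=\kappa(n)>0,
$$

together with the corresponding formulae for collections and for Stokes matrices (Theorem 4.2). It is conjectured that every exceptional bundle on $\mathbb P^n$ is constructive (cf. [GR, BP]). We do not address this conjecture, so for arbitrary exceptional bundles our formula gives a lower bound.

We encode a Stokes matrix by a tuple of reflections, as in [D, U]. Ranks and Stokes entries then become functions of simple closed curves on a sphere with $n+2$ punctures. The main step is the construction, for every $n$, of explicit polyhedral cones that are mapped into one another by the reflections, up to sign. It shows that the logarithms of our functions agree, within a bounded error, with a continuous function on geodesic currents. The equidistribution theorem of Mirzakhani and Erlandsson–Souto then applies. Invariant cones were used for hypergeometric groups in $Sp(4)$ by Brav and Thomas [BT]. The method of counting curves by extending a length function to currents is that of [EPS, ES1].

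Section 1 relates mutations to reflections and to loops. Section 2 constructs the cones. Section 3 identifies bundles with curves and builds the length function. Section 4 contains the count.

### 0.1 Basic notations

We work over $\mathbb C$ and fix

$$n\ge2,\qquad N=n+1,\qquad d=2n-2.$$

A bundle $E$ is *exceptional* if $\mathrm{Ext}^*(E,E)=\mathbb C$. A sequence $(E_0,\dots,E_n)$ of such bundles is an *exceptional collection* if $\mathrm{Ext}^*(E_b,E_a)=0$ for $a<b$. A left mutation replaces two neighbours $(E,F)$ by $(L_EF,E)$, where

$$0\to L_EF\to \mathrm{Hom}(E,F)\otimes E\to F\to0. \tag{0.1}$$

We use the following known facts [GR, Bo] (see also [P]).

* Starting from $(\mathcal O,\dots,\mathcal O(n))$, mutations and their inverses can be iterated indefinitely. They produce exceptional collections of vector bundles without higher Ext groups, and they define an action of the braid group $B$ on $N$ strands. These collections and their members are called *constructive*.
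* Carrying $E_n$ to the first place by $n$ left mutations turns it into $E_n(-N)$. In particular, twists of constructive collections are constructive.
* Let $Q=T_{\mathbb P^n}(-1)$. The collection $(\mathcal O,Q,\Lambda^2Q,\dots,\Lambda^nQ)$ is constructive, and $\chi(\Lambda^iQ,\Lambda^jQ)=\binom N{j-i}$ for $i\le j$.

The *Stokes matrix* of a collection is the unipotent upper triangular matrix $\big(\chi(E_a,E_b)\big)$. All implied constants depend only on $n$.

## 1. Mutations and loops

### 1.1 Reflections

The space $V=K_0(\mathbb P^n)\otimes\mathbb R$ has the basis $e_j=[\Lambda^jQ]$, $0\le j\le n$. We read these indices modulo $N$. Put

$$(b,b')=\chi(b,b')+\chi(b',b).$$

A vector $e$ with $(e,e)=2$ defines the reflection $r_e(b)=b-(b,e)e$, and we write $r_j=r_{e_j}$. By (0.1),

$$[L_EF]=-r_{[E]}[F]. \tag{1.1}$$

Thus a mutation replaces the corresponding pair of reflections $(r,r')$ by $(rr'r,\,r)$.

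### 1.2 Distinguished systems

Let $u_j=e^{2\pi ij/N}$ and $\Sigma=\mathbb C\setminus\{u_0,\dots,u_n\}$. Cut $\Sigma$ along the rays $\ell_j=\{su_j:s>1\}$. The result is a polygon whose sides, in cyclic order, are

$$\ell_0^-,\ \ell_0^+,\ \ell_1^-,\ \ell_1^+,\ \dots,\ \ell_n^-,\ \ell_n^+.$$

The vertex between $\ell_j^-$ and $\ell_j^+$ is $u_j$. The vertex between $\ell_j^+$ and $\ell_{j+1}^-$ is $\infty$. Let $x_j$ be the loop that leaves the polygon through $\ell_j^-$ and returns through $\ell_j^+$. These loops freely generate $\pi=\pi_1(\Sigma)$, and $c=x_0x_1\cdots x_n$ is a large circle. Define

$$\rho:\pi\to GL(V),\qquad\rho(x_j)=r_j.$$

We write $[g]$ for the closed curve defined by $g\in\pi$. A closed curve is *essential* if it is homotopic neither to a point nor into a puncture.

We recall some standard facts on braids [FM, Ch. 9]. As the mapping class group of a large disc with $N$ punctures, $B$ acts faithfully on $\pi$ and fixes $c$. Its centre acts by conjugation by the powers of $c$. The quotient $\Gamma$ of $B$ by its centre is the group of mapping classes of $\Sigma$ that fix the puncture $\infty$. The stabilizer of $x_0$ in $B$ is the braid group of the last $n$ strands. This subgroup and the centre together generate the stabilizer of the curve $[x_1\cdots x_n]$.

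A *distinguished system* is an image $(t_0,\dots,t_n)$ of $(x_0,\dots,x_n)$ under an element of $B$. The Hurwitz moves

$$(t_{a-1},t_a)\mapsto(t_{a-1}t_at_{a-1}^{-1},\ t_{a-1})$$

define a second action of $B$ on distinguished systems. It commutes with the first one and is also simply transitive.

Attach the collection $(\Lambda^jQ)_j$ to the system $(x_j)_j$, and match Hurwitz moves with mutations. This attaches a constructive collection to every distinguished system, and all constructive collections arise in this way. Let $\mathcal T\subset\pi$ be the set of members of distinguished systems.

**Lemma 1.1:** *The bundle attached to a member $t$ of a distinguished system depends only on $t$. Denote it by $E_t$. Then $E_{ctc^{-1}}=E_t(-N)$, and*

$$[E_t]=\pm\rho(w)e_i\qquad\text{if }t=wx_iw^{-1}. \tag{1.2}$$

**Proof:** Hurwitz moves and their inverses can carry any member to the first or to the last place without changing it or its bundle. In particular, $\mathcal T$ is the orbit of $x_0$ under $B$.

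By the description of the stabilizer of $x_0$, two systems with the same first member differ by moves in the last $n$ places. Such moves do not affect the first bundle. Hence $E_t$ is well defined.

If $t$ is in the last place, $n$ Hurwitz moves bring $ctc^{-1}$ to the first place, with the bundle $E_t(-N)$. Finally, by (1.1) and induction, $\rho(t)$ is the reflection in $[E_t]$. This gives (1.2). Q.E.D.

For $t\in\mathcal T$ put

$$\gamma_t=[t^{-1}c].$$

This is an essential simple closed curve, since it is an image of $[x_1\cdots x_n]$. By the description of the stabilizer of the latter curve, $t\mapsto\gamma_t$ induces a bijection

$$\mathcal T/(\text{conjugation by }c)\ \longrightarrow\ \Gamma\cdot\gamma_{x_0}. \tag{1.3}$$

Stokes entries also belong to curves. For $a<b$ in a distinguished system, $[t_at_b]$ is an essential simple closed curve around two of the points $u_j$, and [U, Lemma 3.1]

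$$\operatorname{Tr}\rho(t_at_b)=N-4+\chi(E_{t_a},E_{t_b})^2. \tag{1.4}$$

## 2. Invariant cones

### 2.1 A periodic Pascal triangle

Write $b\in V$ as $\sum b_je_j$ and extend $(b_j)$ to an $N$-periodic sequence. For integers $l\le m$ define the *entry*

$$[l,m]=[l,m]_b=\sum_{k=0}^{m-l}\binom{m-l}{k}b_{l+k}.$$

We call $m-l$ its *span*. Entries are unchanged by the shift $(l,m)\mapsto(l+N,m+N)$, and

$$[l,m]=[l,m-1]+[l+1,m]\qquad(l<m). \tag{2.1}$$

Since $\operatorname{rk}\Lambda^jQ=\binom nj$ and $\binom Nk=\binom N{N-k}$, we have

$$\operatorname{rk}b=[0,n],\qquad (b,e_j)=[j-N,j]. \tag{2.2}$$

Let $V_0$ be the subspace on which all entries of span one vanish. All entries of positive span vanish on $V_0$, so every $r_j$ fixes $V_0$ pointwise. In this section we use only entries of positive span, and we work in $V/V_0$.

For an index $p$ and $1\le k\le n$, put

$$\alpha_k=[p,p+k],\qquad\beta_k=[p-k,p].$$

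Let $C_p$ be the closed convex cone defined by the inequalities $\alpha_k,\beta_k\ge0$ for $1\le k\le n$ and

$$\big|[l,l+k]\big|\le\min(\alpha_m,\beta_m)\qquad\text{for }p<l<l+k<p+N,\quad1\le m\le k. \tag{2.3}$$

Let $C_p^\circ$ be the open cone on which all these inequalities are strict. We shall use four elementary properties.

**(A)** $e_p\in C_p^\circ$. Indeed, for $b=e_p$ all $\alpha_k,\beta_k$ equal $1$, and the left side of (2.3) vanishes.

**(B)** If $0\ne b\in C_p$, then $\alpha_1+\beta_1>0$. Otherwise, by (2.3), all entries of span one would vanish.

**(C)** If $l\le p\le m$ and $1\le m-l\le n$, then $[l,m]$ is a nonempty sum of terms $\alpha_k,\beta_k$. This follows by iterating (2.1). For instance,

$$[p-1,m]=\beta_1+\alpha_1+\dots+\alpha_{m-p}. \tag{2.4}$$

**(D)** Let $b\in C_p$, $l<p<m$ and $m-l\le n$. Then $[l,m]\ge[l',m']$ for every subinterval of positive span containing $p$. To see this, remove endpoints one at a time using (2.1), keeping $p$ in the interior until the last step. Each discarded term is nonnegative by (C).

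**Theorem 2.1:** *Let $j\not\equiv p$ and $0\ne b\in C_p$. Put $b'=-r_jb$, and let $\alpha'_k,\beta'_k$ be the quantities attached to $b'$ and the index $j$.*

1. *We have $b'\in C_j$.*
2. *All $\beta'_k$ are positive if $j\not\equiv p+1$, or if all $\beta_k$ are positive. All $\alpha'_k$ are positive if $j\not\equiv p-1$, or if all $\alpha_k$ are positive.*
3. *If all $\alpha_k,\beta_k$ are positive, then $b'\in C_j^\circ$.*

**Proof:** By cyclic symmetry we may take $j=0$ and $1\le p\le n$. The symmetry $b_i\mapsto b_{-i}$ commutes with $r_0$, maps $C_p$ to $C_{-p}$, and exchanges $\alpha$ with $\beta$. It is therefore enough to prove the assertions about $\beta'$. All entries below refer to $b$.

We have $b'=-b+[0,N]\,e_0$. By (2.1),

$$\beta'_m=[0,N]-[N-m,N]=\sum_{l=0}^{n-m}[l,n]\qquad(1\le m\le n). \tag{2.5}$$

On subintervals of $\{1,\dots,n\}$ the entries of $b'$ are the negatives of those of $b$. So, besides the sign of $\beta'_m$, we must compare $\beta'_m$ with $|[l,l+k]|$ for $1\le l<l+k\le n$ and $m\le k$.

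Suppose such an interval misses $p$. If it lies to the right of $p$, then (2.3) gives $|[l,l+k]|\le[p,p+k]$. If it lies to the left, then (2.3) and periodicity give $|[l,l+k]|\le[p-k,p]$. The new interval is again contained in $\{1,\dots,n\}$. Thus it suffices to compare $\beta'_m$ with the entries

$$z=[l,l+k],\qquad 1\le l\le p\le l+k\le n,\quad m\le k\le n-1.$$

There are three cases.

• $p=n$. Here $z=\beta_k$, and (2.5) reads $\beta'_m=\beta_m+\dots+\beta_n$. Hence

$$\beta'_m\ge\beta_n,\qquad\beta'_m\ge z+\beta_n.$$

• $1<p<n$. The terms of (2.5) with $l\le p$ are nonnegative by (C). A term with $l>p$ is at least $-\alpha_{n-l}$ by (2.3). If such terms occur, then so does the term with $l=p-1\ge1$, and by (2.4) it compensates all of them. Therefore

$$\beta'_m\ge[0,n]=[1,n]+[0,n-1].$$

By (D), the entry $[1,n]$ is at least $z$ and at least $[p-1,p+1]=\alpha_1+\beta_1$. Hence

$$\beta'_m\ge\alpha_1+\beta_1,\qquad\beta'_m\ge z+[0,n-1].$$

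• $p=1$. Here $z=\alpha_k$. By (2.4), $\beta'_n=[0,n]\ge\alpha_1+\beta_1$. For $m<n$, formula (2.5) becomes

$$\beta'_m=\beta_1+(\alpha_1+\dots+\alpha_{n-1})+\alpha_{n-1}+\sum_{i=m}^{n-2}[n-i,n].$$

By (2.3), each $[n-i,n]$ in the last sum is at least $-\alpha_i$ and also at least $-\beta_1$. Using the first bound throughout gives $\beta'_m\ge\beta_1$. For any $h$ with $1\le h\le n-1$, we may instead use the second bound for $i=h$, if that term occurs, and the first bound for the others. This gives $\beta'_m\ge\alpha_h+\alpha_{n-1}$. Taking $h=1$ and $h=k$, we obtain

$$\beta'_m\ge\max(\alpha_1,\beta_1),\qquad\beta'_m\ge z+\alpha_{n-1}.$$

The two final inequalities in each case prove part 1. The first of them, together with (B), proves part 2. If all $\alpha_k,\beta_k$ are positive, then so are $\beta_n$, $[0,n-1]$ and $\alpha_{n-1}$ in the respective cases. This proves part 3. Q.E.D.

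### 2.2 Growth of the roots

A *path* with $m$ steps is a sequence $J=(j_0,\dots,j_m)$ in $\mathbb Z/N$ in which consecutive terms are distinct. Put

$$M_J=(-r_{j_m})\cdots(-r_{j_1}),\qquad v_J=M_Je_{j_0}.$$

By Theorem 2.1, $M_JC_{j_0}\subset C_{j_m}$ and $v_J\in C_{j_m}^\circ$. By (2.2) and (C), the linear forms $\operatorname{rk}$ and $(\,\cdot\,,e_j)=\alpha_n+\beta_n$ are nonnegative on $C_j$ and positive on $C_j^\circ$. In particular, $v_J$ has positive rank, and we can define

$$f(J)=\log\,(v_J,e_{j_m}).$$

This is the logarithm of a positive integer, so $f\ge0$. For $m\ge1$,

$$e^{f(J)}=\big|(r_{j_{m-1}}\cdots r_{j_1}e_{j_0},\,e_{j_m})\big|. \tag{2.6}$$

Hence $f$ is unchanged when the path is reversed.

**Lemma 2.1:** *The vector $v_J$ determines $J$.*

**Proof:** Let $h_i(b)=[i+1,i+n]$. This entry does not involve $b_i$, so $h_i\circ r_i=h_i$. By (C), $h_i$ is positive on $C_j^\circ$ for every $j\not\equiv i$.

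Thus $h_i(v_J)>0$ for $i\ne j_m$. For $i=j_m$ we have $h_i(v_J)=0$ if $m=0$, and

$$h_i(v_J)=-h_i\big(v_{(j_0,\dots,j_{m-1})}\big)<0$$

if $m\ge1$. So $v_J$ determines $j_m$ and tells whether $m=0$. If $m\ge1$, apply $-r_{j_m}$ and continue by induction. Q.E.D.

Call a path *admissible* if no $N+3$ consecutive terms form an arithmetic progression with difference $+1$ or with difference $-1$.

**Theorem 2.2:** *There are constants $K$ and $m_0$ such that the following holds for all admissible paths $J=(j_0,\dots,j_m)$.*

1. *If a linear form $\lambda$ is nonnegative on $C_{j_m}$ and $\lambda(e_{j_m})>0$, then*
$$\big|\log\lambda(v_J)-f(J)-\log\lambda(e_{j_m})\big|\le K.$$
2. *For $0\le k\le m$,*
$$\big|f(J)-f(j_0,\dots,j_k)-f(j_k,\dots,j_m)\big|\le K. \tag{2.7}$$
3. *We have $f(J)\ge\lfloor m/m_0\rfloor$.*

**Proof:** 1. Consider an admissible path $I$ with $N+3$ steps, from $p$ to $j$. Among its first $N+2$ steps, at least one differs from $+1$ and at least one differs from $-1$. Apply these steps to a nonzero vector of $C_p$. By part 2 of Theorem 2.1, all the quantities $\alpha_k,\beta_k$ are positive afterwards. By part 3, the last step leads into the open cone. Hence

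$$M_I(C_p\setminus0)\subset C_j^\circ.$$

There are finitely many such $I$, and the set of rays of $C_p$ is compact. There are also only finitely many paths with fewer than $N+3$ steps. Consequently the vectors $e^{-f(J)}v_J$, for admissible $J$ ending at $j$, lie in a compact subset of $C_j^\circ$.

Since also $e_j\in C_j^\circ$, there is a $K$ such that

$$e^{-f(J)}v_J-e^{-K}e_j\in C_j,\qquad e^{K}e_j-e^{-f(J)}v_J\in C_j$$

for all these $J$. Now apply $\lambda$.

2. Apply part 1 to the path $(j_0,\dots,j_k)$ and the form $\lambda(b)=(M_{(j_k,\dots,j_m)}b,\,e_{j_m})$.

3. A bound on $f(J)$ confines $v_J$ to a bounded set, and the entries of $v_J$ are integers. By Lemma 2.1, only finitely many admissible paths have $f(J)<K+1$. Choose $m_0$ larger than the number of steps of each of them. Cut $J$ into pieces of $m_0$ steps and a remainder, and use (2.7) and $f\ge0$. Q.E.D.

## 3. Ranks as lengths of curves

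### 3.1 Words of simple curves

The *index* of a letter $x_j^{\pm1}$ is $j$. A closed curve $\gamma$ is represented by a cyclically reduced word, whose length we denote by $|\gamma|$. The indices of its letters form a periodic sequence.

**Lemma 3.1:** *If $\gamma$ is essential and simple, then every finite segment of its index sequence is an admissible path.*

**Proof:** Draw $\gamma$ as a simple curve meeting the cuts as few times as possible. Inside the polygon it consists of disjoint chords, each joining two different sides, and its crossings spell the cyclically reduced word.

We claim that the corners at a given puncture cannot all be cut off by chords. Suppose they are, and take in each of these corners the chord nearest to the vertex. No other chord meets the triangle it cuts off. Its endpoints are therefore the points of $\gamma$ nearest to the puncture on the adjacent cuts. These chords join up into a loop around the puncture. This loop must be all of $\gamma$, a contradiction.

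A subword $x_j^{\pm2}$ would cut off the only corner at $u_j$. Hence consecutive indices are distinct.

Now suppose that three consecutive letters have indices $j-1,j,j+1$. If the middle letter were $x_j^{-1}$, one chord would join a side of index $j-1$ to $\ell_j^+$. The next would join $\ell_j^-$ to a side of index $j+1$. Since $N\ge3$, these chords would cross. So the middle letter is $x_j$.

A progression of $N+3$ indices with difference $+1$ therefore contains a subword $x_jx_{j+1}\cdots x_{j+N}$. This subword cuts off all $N$ corners at $\infty$, which is impossible. For difference $-1$, reverse the curve. Q.E.D.

We next write down the word of $\gamma_t$. Let $t=wx_iw^{-1}\in\mathcal T$, where $w$ is reduced and does not end in $x_i^{\pm1}$. Write $w=w_0w_1$, where $w_0$ is the longest prefix of $w$ that is also a prefix of a positive or negative power of $c$. Then

$$c'=w_0^{-1}cw_0=x_{j+1}\cdots x_j$$

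is a cyclic rotation of $c$, for some $j$. The last letter of $w_0$, if there is one, is $x_j$ or $x_{j+1}^{-1}$.

Suppose that $w_1$ is nonempty. Its first letter is neither $x_{j+1}$ nor $x_j^{-1}$, because $w$ is reduced and $w_0$ is maximal. The cyclically reduced word of $\gamma_t$ is therefore

$$x_i^{-1}\,w_1^{-1}\,c'\,w_1. \tag{3.1}$$

**Lemma 3.2:** *The map $t\mapsto E_t$ is injective. Consequently $E_t\mapsto\gamma_t$ is a bijection from the constructive bundles, taken modulo twists by $\mathcal O(N)$, onto $\Gamma\cdot\gamma_{x_0}$.*

**Proof:** First, consecutive letters of $wx_i$ have distinct indices. This is clear if $w_1$ is empty. Otherwise apply Lemma 3.1 to (3.1). It gives the assertion for $w_1x_i$, and it shows that the first index of $w_1$ is neither $j$ nor $j+1$.

Thus the indices of $wx_i$, read from right to left, form a path $J$. By (1.2) and positivity of ranks, $[E_t]=v_J$.

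Suppose that $E_t\simeq E_{t'}$. By Lemma 2.1, the elements $t$ and $t'$ have the same image in the free product

$$W=\pi/\langle\!\langle x_0^2,\dots,x_n^2\rangle\!\rangle=(\mathbb Z/2)*\dots*(\mathbb Z/2).$$

The action of $B$ descends to $W$, since braids send generators to conjugates of generators. Choose $\varphi\in B$ with $\varphi(t)=x_0$. Then $\varphi(t')\in\mathcal T$ has the same image in $W$ as $x_0$.

By the first paragraph, the reduced word of $\varphi(t')$ remains reduced in $W$. It therefore has length one, and $\varphi(t')=x_0$. Hence $t=t'$. The last assertion follows from Lemma 1.1 and (1.3). Q.E.D.

### 3.2 A length function on currents

A *geodesic current* on the compact core of $\Sigma$ can be described as follows [K]. It is a function $\mu\ge0$ on the nonempty reduced words such that

$$\mu(v)=\mu(v^{-1})=\sum_y\mu(vy),$$

where $y$ runs over the letters for which $vy$ is reduced. Currents carry the topology of pointwise convergence. Put $|\mu|=\sum_j\mu(x_j)$. The set $\{|\mu|\le1\}$ is compact.

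A closed curve is identified with the current that counts the occurrences of $v$ and of $v^{-1}$ in one period of its word. Let $\mathcal K$ be the closed convex cone spanned by the essential simple closed curves.

**Theorem 3.1:** *There is a continuous function $\mathcal L:\mathcal K\to[0,\infty)$, additive and homogeneous of degree one, such that $\mathcal L(\mu)\ge|\mu|/m_0$ and*

$$\log\operatorname{rk}E_t=\tfrac12\mathcal L(\gamma_t)+O(1), \tag{3.2}$$

$$\log\chi(E_{t_a},E_{t_b})=\tfrac12\mathcal L([t_at_b])+O(1). \tag{3.3}$$

*Here $t\in\mathcal T$ is arbitrary, and $t_a,t_b$ with $a<b$ are members of an arbitrary distinguished system.*

**Proof:** If the indices of a reduced word $v$ form an admissible path, write $f(v)$ for the value of $f$ on that path. For $m\ge1$ put

$$\mathcal L_m(\mu)=\frac1{2m}\sum_v\mu(v)f(v),$$

where $v$ runs over such words with $m+1$ letters. This is a continuous linear function of $\mu$.

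Let $\gamma$ be essential and simple, with index sequence $(j_s)$. Write $f_{a,b}=f(j_a,\dots,j_b)$. Let $q\ge1$ and $P=q|\gamma|$. By Lemma 3.1 and the symmetry of $f$,

$$q\,\mathcal L_m(\gamma)=\frac1m\sum_{s=0}^{P-1}f_{s,s+m}.$$

Cutting at a multiple of $P$ and using (2.7), we get $|f_{a,a+P}-f_{0,P}|\le2K$ for all $a$. Now cut the segment from $a$ to $a+mP$ in two ways: into $P$ pieces of $m$ steps, and into $m$ pieces of $P$ steps. By (2.7),

$$\Big|\sum_{i=0}^{P-1}f_{a+im,\,a+(i+1)m}-m\,f_{0,P}\Big|\le KP+3Km.$$

Sum over $a=0,\dots,m-1$. The starting points $a+im$ run through each residue modulo $P$ exactly $m$ times. Dividing by $m^2q$, we obtain

$$\Big|\mathcal L_m(\gamma)-\frac1q\,f_{0,q|\gamma|}\Big|\le\frac{K|\gamma|}m+\frac{3K}q. \tag{3.4}$$

Comparing two values of $m$ and letting $q\to\infty$ gives

$$|\mathcal L_m(\mu)-\mathcal L_{m'}(\mu)|\le K|\mu|\Big(\frac1m+\frac1{m'}\Big)$$

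for $\mu=\gamma$. By linearity and continuity, this holds for all $\mu\in\mathcal K$. So $\mathcal L_m$ converges locally uniformly on $\mathcal K$ to a continuous, additive and homogeneous function $\mathcal L$.

Letting $m\to\infty$ in (3.4), we find

$$\mathcal L(\gamma)=\lim_{q\to\infty}\frac1q\,f_{0,q|\gamma|},\qquad\big|\mathcal L(\gamma)-f_{0,|\gamma|}\big|\le3K. \tag{3.5}$$

The first formula and part 3 of Theorem 2.2 give $\mathcal L(\gamma)\ge|\gamma|/m_0$. This bound extends to $\mathcal K$.

We prove (3.2). Neither $\operatorname{rk}E_t$ nor $\gamma_t$ changes when $t$ is conjugated by $c$. So we may assume that $w_0$ has fewer than $N$ letters. Only finitely many such $t$ have $w_1$ empty, and we may disregard them.

Let $J$ be the index sequence of $x_i^{-1}w_1^{-1}$, and let $p$ be its last term. By (3.1), one period of the index sequence of $\gamma_t$ consists of $J$, then $N+1$ further steps, and then $J$ reversed. Hence (2.7) and (3.5) give

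$$\mathcal L(\gamma_t)=2f(J)+O(1).$$

On the other hand, $\operatorname{rk}E_t=\lambda(v_J)$, where

$$\lambda=(-1)^{|w_0|}\operatorname{rk}\circ\,\rho(w_0).$$

The index $p$ followed by the indices of $w_0$ in reverse order is a path, as we saw in the proof of Lemma 3.2. By Theorem 2.1, the form $\lambda$ is therefore nonnegative on $C_p$ and positive at $e_p$. Only finitely many forms $\lambda$ occur. Part 1 of Theorem 2.2 now gives $\log\operatorname{rk}E_t=f(J)+O(1)$, and (3.2) follows.

For (3.3), conjugate the pair $(t_a,t_b)$ to the form $(x_i,\ wx_kw^{-1})$. Here $i\ne k$, and we can take $w$ reduced, not starting with $x_i^{\pm1}$ and not ending in $x_k^{\pm1}$. Then $x_iwx_kw^{-1}$ is the cyclically reduced word of $[t_at_b]$.

Let $J$ be the index sequence of $x_iwx_k$. One period of the curve consists of $J$ followed by $J$ reversed, so $\mathcal L([t_at_b])=2f(J)+O(1)$. Since $\chi(E_{t_a},E_{t_b})\ge0$ and $\chi(E_{t_b},E_{t_a})=0$, formulae (1.2) and (2.6) give

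$$\chi(E_{t_a},E_{t_b})=|(e_i,\rho(w)e_k)|=e^{f(J)}.$$

This proves (3.3). Q.E.D.

## 4. The asymptotic formulae

### 4.1 Counting curves

The surface $\Sigma$ is a sphere with $n+2$ punctures, so its space of measured laminations has dimension $d=2n-2$. This space is contained in $\mathcal K$. It carries the Thurston measure $\mathfrak m$, a nonzero Radon measure with $\mathfrak m(sU)=s^d\mathfrak m(U)$. The group $\Gamma$ has finite index in the mapping class group of $\Sigma$.

**Theorem 4.1 (Mirzakhani; Erlandsson–Souto):** *Let $\gamma$ be a nonempty combination of essential closed curves with positive integer coefficients. There is a constant $\mathfrak c(\gamma)>0$ such that*

$$\frac1{X^d}\sum_{\gamma'\in\Gamma\cdot\gamma}\delta_{\gamma'/X}\ \longrightarrow\ \mathfrak c(\gamma)\,\mathfrak m\qquad(X\to\infty)$$

*in the weak-$*$ topology on Radon measures on the space of currents.*

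**Proof:** See [M1] for simple curves, and [ES1, Th. 8.1] in general (cf. [M2]).

All these measures are carried by $\mathcal K$ when the components of $\gamma$ are simple. By Theorem 3.1, the set $\{\mathcal L\le1\}$ is a compact neighbourhood of $0$ in $\mathcal K$. Its boundary lies in $\{\mathcal L=1\}$, which is $\mathfrak m$-null by homogeneity. For such $\gamma$ we therefore have

$$\#\{\gamma'\in\Gamma\cdot\gamma:\ \mathcal L(\gamma')\le X\}\sim\mathfrak c(\gamma)\,\mathfrak m\{\mathcal L\le1\}\,X^d, \tag{4.1}$$

with a finite positive constant.

We also need to bound several curves at once. Results of this kind are proved in [ES2]. The one we need follows quickly from (4.1).

**Lemma 4.1:** *Let $\gamma_1,\dots,\gamma_k$ be essential simple closed curves that together fill $\Sigma$. Then*

$$X^{-d}\,\#\{\varphi\in\Gamma:\ \mathcal L(\varphi\gamma_i)\le X\text{ for all }i\}$$

*has a finite positive limit as $X\to\infty$.*

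**Proof:** Consider the measures

$$\nu_X=X^{-d}\sum_{\varphi\in\Gamma}\delta_{(\mathcal L(\varphi\gamma_1),\dots,\mathcal L(\varphi\gamma_k))/X}$$

on $[0,\infty)^k$. They satisfy $\nu_X(sU)=s^d\nu_{sX}(U)$.

Let $a\in\mathbb Q_{>0}^k$. The combination $\sum a_i\gamma_i$ fills $\Sigma$, so its stabilizer in $\Gamma$ is finite. Clear denominators and apply (4.1). By additivity of $\mathcal L$, we get

$$\nu_X\{y:\ a\cdot y\le s\}\longrightarrow A(a)\,s^d,\qquad0<A(a)<\infty.$$

The underlying counting function is monotone and vanishes near zero. So, for fixed $a$, the left side is at most a constant times $s^d$, uniformly in $X$ and $s$.

It follows that the $\nu_X$ are locally uniformly bounded. It also follows that every weak-$*$ limit point $\nu$ as $X\to\infty$ satisfies

$$\int e^{-a\cdot y}\,d\nu(y)=d!\,A(a)\qquad\text{for all }a\in\mathbb Q^k_{>0}.$$

A measure is determined by its Laplace transform, so $\nu_X$ converges to a nonzero measure $\nu$.

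This measure is homogeneous of degree $d$. Hence it gives no mass to $\{\max y_i=1\}$, and $\nu_X([0,1]^k)\to\nu([0,1]^k)\in(0,\infty)$. Q.E.D.

### 4.2 Bundles, collections and Stokes matrices

We can now prove the main result.

**Theorem 4.2:** *For every $n\ge2$ there are positive constants $\kappa_1,\kappa_2,\kappa_3$ such that the following holds as $R\to\infty$.*

1. *The number of constructive exceptional bundles on $\mathbb P^n$ of rank at most $R$, up to twist by line bundles, is asymptotic to*
$$\kappa_1(\log R)^{2n-2}.$$
2. *The number of constructive collections $(E_0,\dots,E_n)$ with all ranks at most $R$, up to a common twist, is asymptotic to*
$$\kappa_2(\log R)^{2n-2}.$$
3. *The number of distinct Stokes matrices of constructive collections with all entries at most $R$ is asymptotic to*
$$\kappa_3(\log R)^{2n-2}.$$

**Proof:** 1. Each class modulo twists by $\mathcal O(1)$ consists of exactly $N$ classes modulo twists by $\mathcal O(N)$. By Lemma 3.2 and (3.2), there is a constant $K'$ such that $N$ times the required number lies between the two numbers

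$$\#\{\gamma\in\Gamma\cdot\gamma_{x_0}:\ \mathcal L(\gamma)\le2\log R\pm K'\}.$$

Formula (4.1) gives the assertion, with

$$\kappa_1=\frac{2^{2n-2}}{n+1}\ \mathfrak c(\gamma_{x_0})\ \mathfrak m\{\mathcal L\le1\}.$$

2. By Lemma 3.2, constructive collections correspond bijectively to distinguished systems. Modulo twists by $\mathcal O(N)$, they correspond to the elements $\varphi\in\Gamma$. By (3.2), the logarithm of the rank of the member in place $a$ is $\frac12\mathcal L(\varphi\gamma_{x_a})+O(1)$.

The curves $\gamma_{x_0},\dots,\gamma_{x_n}$ bound neighbourhoods of disjoint arcs from $\infty$ to $u_0,\dots,u_n$. The complement of these arcs is a disc, so the curves fill $\Sigma$. Apply Lemma 4.1 with $X=2\log R\pm K'$ and divide by $N$.

3. By (3.3), the Stokes matrix attached to $\varphi\in\Gamma$ has entries $s_{ab}$ with

$$\log s_{ab}=\tfrac12\mathcal L(\varphi[x_ax_b])+O(1)\qquad(a<b).$$

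The curves $[x_ax_b]$ fill $\Sigma$, since the chain $[x_0x_1],\dots,[x_{n-1}x_n]$ already does. By Lemma 4.1, the number of $\varphi$ with all $s_{ab}\le R$ is finite and asymptotic to a positive constant times $(\log R)^d$.

By (1.1), the Stokes matrix of a mutated collection depends only on the Stokes matrix of the original one. So the Stokes matrices form a single orbit of $B$, on which the centre acts trivially. The map sending $\varphi$ to its Stokes matrix is equivariant for the Hurwitz action. Its fibres therefore all have the same cardinality, which is finite by the preceding count. Dividing by this cardinality finishes the proof. Q.E.D.

In particular, only $O((\log R)^{2n-2})$ integers up to $R$ are ranks of constructive bundles on $\mathbb P^n$.

**Example 1.** $n=2$. All exceptional bundles are constructive, and the Stokes matrices correspond to the positive integer solutions of

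$$x^2+y^2+z^2=xyz.$$

These are the ordered Markov triples multiplied by $3$. Part 3 of the theorem gives the leading term of Zagier's formula [Z]. Here $\kappa_3=6C$, where $C=0.1807\ldots$ is his constant for unordered triples.

**Example 2.** $n=3$. The collection $(\mathcal O,Q,\Lambda^2Q,\mathcal O(1))$ has the Stokes matrix

$$\begin{pmatrix}1&4&6&4\\0&1&4&6\\0&0&1&4\\0&0&0&1\end{pmatrix}.$$

The paths $(2,1)$ and $(3,1)$ give the classes $4e_1-e_2$ and $6e_1-e_3$ of the bundles $L_Q\Lambda^2Q$ and $L_Q\mathcal O(1)$, of ranks $9$ and $17$. All three counting functions grow like $(\log R)^4$.

By Nogin's theorem [N], the Gram matrix of every semiorthonormal basis of $K_0(\mathbb P^3)$ lies, up to signs, in the braid orbit of the matrix above. So for $n=3$ part 3 counts all these Gram matrices up to signs. For $n=4$ and $n=6$ the braid action on such bases is not transitive [El].
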